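\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\pf}{\noindent{\bf Proof.~}}
\newcommand{\bsq}{\hfill$\blacksquare$\medskip}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\KK}{\mathbb K}
\newcommand{\FF}{\mathbb F}
\newcommand{\sA}{\mathcal A}
\newcommand{\sF}{\mathcal F}
\newcommand{\sH}{\mathcal H}
\newcommand{\sP}{\mathcal P}
\newcommand{\sQ}{\mathcal Q}
\newcommand{\su}{\mathsf u}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\Large\bf Apollonian Circle Packings:\\[3pt] Primes in Almost All Integral Packings}\\[1.5\baselineskip]
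{\bf ABSTRACT}
\end{center}
Fuchs and Sanden conjectured a prime number theorem for each bounded primitive integral Apollonian packing: the circles of prime curvature, weighted by the logarithm of the curvature, should number $L(2,\chi_4)$ times the total. We prove this formula for almost all packings whose bounding circle has curvature at most $R$. It holds for curvatures up to $T$ as soon as the expected number of primes tends to infinity, and for $T$ as large as $R^{1+\eta_0}$, where $\eta_0>0$ is absolute. We also prove cancellation of the M\"obius function along the curvatures, and we show that almost every packing contains three mutually tangent circles whose curvatures are prime up to one unavoidable factor $2$ or $4$. The main tool is a bilinear estimate for the values of two binary Hermitian forms. It passes the square-root barrier of the circle method by means of equidistribution on Hilbert modular quotients.

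\section{Introduction}

Four mutually tangent circles with integer curvatures generate an Apollonian packing in which every curvature is an integer. Graham, Lagarias, Mallows, Wilks and Yan \cite[Theorem 6.3]{G2} showed that the bounded primitive packings of this kind all sit inside one super-packing, indexed by its circles with center in a unit square. They therefore form an arithmetic family, ordered by the curvature of the bounding circle. This paper studies primes across that family.

For a bounded primitive integral packing $\sP$, let $N_\sP(T)$ be the number of circles with curvature in $(0,T]$. Let $\psi_\sP(T)$ be the sum of $\log p$ over those whose curvature is a prime $p$. Kontorovich and Oh \cite{KO} proved that $N_\sP(T)\sim c_\sP T^\delta$, where $\delta=1.3056\ldots$. Fuchs and Sanden \cite{FS} conjectured that
\begin{equation}\label{FS}
\psi_\sP(T)\sim L(2,\chi_4)\,N_\sP(T),\qquad L(2,\chi_4)=0.9159\ldots .
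\end{equation}
An upper bound of the right order is proved in \cite{KO}. Sarnak \cite{Sa} showed that every packing has infinitely many prime circles, and infinitely many tangent pairs of them. Bourgain \cite{Bo} showed that a positive proportion of the primes occur as curvatures. Bourgain and Kontorovich \cite{BK} showed that almost all admissible integers occur, although reciprocity can exclude infinitely many \cite{HKRS}. Connected clusters of prime circles are studied in \cite{Fr}.

These existence results use circles reached by a long excursion in the stabilizer of one circle. Such circles are a vanishing proportion of the packing, so they cannot give \eqref{FS}. The method also stops at pairs. The circles tangent to two given ones have curvatures given by a quadratic polynomial in one variable, and no such polynomial is known to take infinitely many prime values.

We prove \eqref{FS}, and pass from pairs to triples, for almost all packings. The theorems are averages over the family, and in \eqref{FS} the size of $T$ is limited by a power of the bounding curvature. We do not prove \eqref{FS} as $T\to\infty$ for any fixed packing.

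The closest earlier results of this type are Schinzel's hypothesis and the Bateman--Horn conjecture for almost all polynomials, due to Skorobogatov and Sofos \cite{SS} and to Browning, Sofos and Ter\"av\"ainen \cite{BST}. We follow them in estimating a variance. Their parameters are free, whereas ours lie on the Descartes cone, and the variance becomes a correlation of primes at two quadratic forms in only four variables. Heath-Brown and Pierce \cite{HBP} treat simultaneous prime values of nonsingular pairs in five or more variables. In four variables even square-root cancellation gives an error as large as the main term. A related bilinear problem, on the coordinates of imaginary quadratic integers, is treated by Green and Sawhney \cite{GS} with Gowers norms. Our method is different. As in Marklof \cite{Ma}, we view the exponential sum as a function on a homogeneous space. We then use Margulis's thickening argument, and an averaging device from Venkatesh \cite{Ve}, to show that pieces of this sum are almost orthogonal on almost every line.

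\section{Summary of Main Results}

Let $\sF(R)$ be the set of bounded primitive integral Apollonian packings, up to congruence, whose bounding circle has curvature $-n$ with $n\le R$. It has $\asymp R^2$ members. ``Almost all'' means all but $o(R^2)$ as $R\to\infty$.

\begin{theorem}\label{pnt}
There is an absolute constant $\eta_0>0$ with the following property. Let $T=T(R)$ satisfy
\[
T\le R^{1+\eta_0},\qquad (T/R)^\delta/\log R\to\infty .
\]
Then for every $\eps>0$, almost all $\sP\in\sF(R)$ satisfy
\[
|\psi_\sP(T)-L(2,\chi_4)N_\sP(T)|\le\eps N_\sP(T).
\]
\end{theorem}

A typical member of $\sF(R)$ has $N_\sP(T)\asymp(T/R)^\delta$. The second condition therefore says only that the expected number of prime circles tends to infinity.

\begin{theorem}\label{mob}
Let $T\le R^{1+\eta_0}$ and $T/R\to\infty$. For every $\eps>0$ and almost all $\sP\in\sF(R)$, the sum of $\mu(b)$ over the circles of $\sP$ with curvature $b\in(0,T]$ is at most $\eps N_\sP(T)$ in absolute value.
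\end{theorem}

A primitive Descartes configuration has two even and two odd curvatures, and in some packings all even curvatures are multiples of $4$. So the powers of $2$ in the next result cannot be avoided.

\begin{theorem}\label{triple}
For every $A>0$, all but $O_A(R^2(\log R)^{-A})$ packings in $\sF(R)$ contain three mutually tangent circles with curvatures
\[
p,\quad q,\quad 2^jr\qquad(p,q,r\text{ odd primes},\ j\in\{1,2\}),
\]
all at most $R(\log R)^{O_A(1)}$.
\end{theorem}

In \S3 we describe circles by Hermitian forms and show that most pairs of circles are in general position. In \S4 we prove the bilinear estimate, Theorem~\ref{bil}. Theorems~\ref{pnt} and~\ref{mob} are proved in \S5, and Theorem~\ref{triple} in \S6.

We write $e(x)=e^{2\pi ix}$ and $\hat f(\theta)=\sum_nf(n)e(-n\theta)$. The letters $c,C$ denote positive absolute constants that may change from line to line. In an exponent, $\epsilon$ is an arbitrarily small positive number.

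\section{Circles as Hermitian Forms}

We identify $\CC^2$ with $\RR^4$ and $\ZZ[i]^2$ with $\ZZ^4$. An {\em integral form} is
\[
H(s)=A|s_1|^2+A'|s_2|^2+x\re(\bar s_1s_2)+y\im(\bar s_1s_2),\qquad (A,A',x,y)\in\ZZ^4 .
\]
Let $\|H\|$ be the largest absolute value of a coefficient. Let $\langle\,,\rangle$ be the symmetric bilinear form with $\langle H,H\rangle=x^2+y^2-4AA'$. For two non-proportional forms put $k=-\langle H,H'\rangle$, and let $\kappa$ be the greatest common divisor of the $2\times2$ minors of their coefficient vectors.

We use the standard spinor parametrization (see \cite{St}):
\[
H_1=\im(\bar s_1s_2),\quad H_2=|s_1|^2-H_1,\quad H_3=|s_2|^2-H_1,\quad H_4=|s_1+s_2|^2-H_1 .
\]
Call $s\in\ZZ[i]^2$ {\em primitive} if $s_1,s_2$ are coprime. Then $(H_j(s))_j$ is a primitive Descartes quadruple with positive sum, and every such quadruple $(b_j)$ arises in this way. Indeed, with $m=(b_4-b_1-b_2-b_3)/2$, the Descartes equation reads $(b_1+b_2)(b_1+b_3)=|m+ib_1|^2$. This says that a primitive Hermitian matrix over the principal ideal domain $\ZZ[i]$ has rank one.

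Let $\sH$ be the set of entries of the vectors $U(H_1,\dots,H_4)^T$, where $U$ runs over the Apollonian group $\sA$. The circles of the packing generated by $(H_j(s))_j$ correspond to the forms $H\in\sH$, and their curvatures are the numbers $H(s)$. We have $\langle H_j,H_j\rangle=1$ and $\langle H_j,H_l\rangle=-1$ for $j\ne l$, and $\sA$ preserves these relations. So $\langle H,H\rangle=1$ for all $H\in\sH$. For distinct $H,H'\in\sH$, the integer $k\ge1$ is the inversive distance of the two circles.

Each packing $\sP$ has a unique root quadruple \cite[\S3]{GN}. Let $s_\sP$ be a corresponding spinor.

\begin{lemma}\label{family}
We have $|\sF(R)|\asymp R^2$. For $0<\eta<1$, all but $O(\eta R^2)$ packings in $\sF(R)$ have $s_\sP/\sqrt R$ in the compact set
\[
\Omega_\eta=\{s\in\CC^2: |s|^2\le2/\eta,\ H_1(s)\le-\eta\}.
\]
\end{lemma}
\pf The root conditions are $n=-H_1(s)>0$, $|s_1|\le|s_2|$ and $-|s_1|^2/2\le\re(\bar s_1s_2)\le0$. They define a cone with nonempty interior, and primitive spinors have positive density in it. This gives the lower bound.

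The conditions imply $|s_1||s_2|\le 2n/\sqrt3$. For given $s_1$ and $n\le R$, the point $s_2$ lies in a rectangle containing $O(R)$ lattice points. This gives the upper bound. Also $|s_2|^2>R/\eta$ forces $|s_1|^2\ll\eta R$, which leaves $O(\eta R^2)$ spinors. Finally, $O(\eta^2R^2)$ packings have $n\le\eta R$. \bsq

Fix $s_*\in\CC^2$ with $H_1(s_*)<0$, and put $\sH(B)=\{H\in\sH:H(s_*)\le B\}$. Call a pair of distinct forms in $\sH(B)$ {\em $K$-good} if $k\ge B^2/K$ and $\kappa\le K$. Put
\[
d_2=\tfrac12,\qquad d_p=\frac1{p+1}\ \ (p\equiv1\bmod4),\qquad d_p=\frac{p+1}{p^2+1}\ \ (p\equiv3\bmod 4).
\]
Then $\prod_p(1-d_p)/(1-1/p)=L(2,\chi_4)$.

\begin{theorem}\label{stats}
The following hold as $B\to\infty$, with constants depending on $s_*$.

(1) $|\sH(B)|\sim c_*B^\delta$ with $c_*>0$, and $\|H\|\ll|H(s_*)|$ for all $H\in\sH$.

(2) For fixed squarefree $W$, uniformly in primitive $s$, the proportion of $H\in\sH(B)$ with $\gcd(H(s),W)=1$ tends to $\prod_{p\mid W}(1-d_p)$.

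(3) The mean of $\log\kappa$ over pairs of distinct forms in $\sH(B)$ is $O(1)$.

(4) The upper limit of the proportion of pairs that are not $K$-good tends to $0$ as $K\to\infty$.
\end{theorem}
\pf Choose $g\in SL_2(\CC)$ with $g(1,0)=s_*$. With $b=H(s_*)$ we can write
\[
H(g(z,1))=b\bigl(|z-z_H|^2-1/(4b^2)\bigr).
\]
The zero sets form a bounded Apollonian packing, with centers $z_H$ and radii $1/(2|b|)$. This gives $\|H\|\ll|b|$. For two inner circles it also gives
\begin{equation}\label{invdist}
k=2bb'|z_H-z_{H'}|^2-\tfrac12(b/b'+b'/b).
\end{equation}

We use the theorem of Oh and Shah \cite[Theorem 1.4]{OS}. Let $\Gamma_0$ be a geometrically finite Kleinian group of exponent $\delta>1$, and let $\mathcal O$ be an infinite, locally finite $\Gamma_0$-orbit of circles. Then the number of circles of $\mathcal O$ of curvature less than $B$ meeting a bounded set $E$ is asymptotic to $\mathrm{sk}(\mathcal O)\,\omega(E)B^\delta$. Here $\omega$ is a measure without atoms that depends only on $\Gamma_0$, we assume $\omega(\partial E)=0$, and $\mathrm{sk}(\mathcal O)>0$ is the skinning size, defined by the Patterson--Sullivan density. This proves (1).

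For (2), let $\tilde\sA$ be generated by $\sA$ and the permutations of the four circles. It acts transitively on $\sH$. Let $\Gamma_0$ consist of its orientation-preserving elements that are trivial modulo $W$. This subgroup is normal of finite index, so its Patterson--Sullivan density is $\tilde\sA$-invariant, and all its orbits in $\sH$ have the same skinning size. The limiting proportion is therefore the probability that a random coordinate of a random vector in the $\sA$-orbit of $(H_j(s))_j$ modulo $W$ is prime to $W$. By Fuchs's strong approximation theorem this is $\prod_{p\mid W}(1-d_p)$; see \cite[\S2]{FS}.

For (3), we first show that a residue class modulo $d$ contains
\begin{equation}\label{class}
O\bigl((B/d)^\delta+\log B\bigr)
\end{equation}
forms of $\sH(B)$. If $H\equiv H'\pmod d$ are distinct, then $d^2$ divides $\langle H-H',H-H'\rangle=2+2k$. If also $b,b'\in(V,2V]$, then \eqref{invdist} gives $|z_H-z_{H'}|\ge\varrho$, where $\varrho=d/(4V)$. The centers lie within $2\varrho$ of the residual set, which has measure zero. For $\varrho\le1$, its $3\varrho$-neighborhood has area
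\[
\ll\varrho+\sum_H\min(b^{-2},\varrho/|b|)\ll\varrho^{2-\delta},
\]
by (1). So there are $O(\varrho^{-\delta}+1)$ such forms. Summing over dyadic $V$ gives \eqref{class}.

If a prime power $d$ divides $\kappa$, then $H\equiv tH'\pmod d$ with $t^2\equiv1\pmod d$. There are at most four such $t$. Moreover $d$ divides $2(H\pm H')\neq0$ for one choice of sign, so $d\ll B$. The mean of $\log\kappa$ is thus
\[
\ll\sum_{d\ll B}(d^{-\delta}+B^{-\delta}\log B)\log d\ll1 .
\]

For (4), part (3) controls $\kappa$. Since $\omega$ has no atoms, the limiting proportion of pairs with $\min(b,b')<\eta B$ or $|z_H-z_{H'}|<\eta$ tends to $0$ with $\eta$. The other pairs have $k\ge\eta^4B^2$ for large $B$, by \eqref{invdist}. \bsq

\section{A Bilinear Estimate}

For large $X$ and a function $F$ on $\ZZ^4$, put
\[
\EE F=X^{-4}\sum_{s\in\ZZ^4}\Phi(s)F(s),\qquad\Phi(s)=e^{-\pi|s|^2/X^2}.
\]

\begin{theorem}\label{bil}
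There are absolute constants $c,\eta_1>0$ with the following property. Let $H,H'$ be integral forms with $\langle H,H\rangle=\langle H',H'\rangle=1$ and $k\ge2$. Suppose that $\|H\|,\|H'\|\le B\le X^{\eta_1}$, where $B\ge2$. Put $N=BX^2$ and $\sigma=B^2/k$. If $f,f':\ZZ\to\CC$ have finite support, $\|f\|_2,\|f'\|_2\le\sqrt N$ and $\sup|\hat f|\le\eps N$, then
\[
\EE f(H)f'(H')\ll\sigma\kappa\,\eps^c+X^{-c}.
\]
\end{theorem}

The proof occupies this section. Note that $1\ll\sigma\le B^2$ and $\kappa\ll B^2$. Put $Y=X^\tau$, where $\tau$ is a small absolute constant. We then take $\eta_1$ so small that each factor $B^C$ below is at most $Y^{1/100}$. We have
\begin{equation}\label{circle}
\EE f(H)f'(H')=X^{-4}\int_{[0,1]^2}\hat f(\theta_1)\hat f'(\theta_2)S(\theta)\,d\theta,
\end{equation}
where $S(\theta)=\sum_s\Phi(s)e(\theta_1H(s)+\theta_2H'(s))$. The typical size of $S$ is $X^2$, so taking absolute values in \eqref{circle} saves nothing.

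\subsection{The pencil}

Write $H(s)=\frac12s^TMs$ and $H'(s)=\frac12s^TM's$. The matrices $M,M'$ are symmetric, integral and unimodular, and they commute with the matrix $J$ of multiplication by $i$. Put $M(\theta)=\theta_1M+\theta_2M'$. As a Hermitian $2\times2$ matrix, $M(\theta)$ has determinant $-D(\theta)$, where
\[
D(\theta)=\theta_1^2-2k\theta_1\theta_2+\theta_2^2 .
\]
So the integer matrix $\Xi=M^{-1}M'$ satisfies $\Xi^2+2k\Xi+1=0$. Since $k^2-1$ is not a square, $\KK=\QQ(\Xi)$ is a real quadratic field. The space $\QQ^4$ is a line over the quartic CM field $\FF=\KK(J)$. For $x\in\RR[\Xi]$, the matrix $Mx$ is symmetric and $JMx$ is antisymmetric.

We identify $\theta\in\RR^2$ with $\theta_1+\theta_2\Xi$. With $\lambda=k+\sqrt{k^2-1}$, put
\[
\theta^+=\theta_1-\theta_2/\lambda,\qquad\theta^-=\theta_2-\theta_1/\lambda,\qquad w(\theta)=(1+N|\theta^+|)(1+N|\theta^-|).
\]
Then $|\theta|\asymp|\theta^+|+|\theta^-|$. The matrix $\theta$ acts on the two eigenplanes of $\Xi$ by $\theta^+$ and $-\lambda\theta^-$. The projections onto these planes have norm $O(B^C)$.

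For $a\in\ZZ^2$ with $\gcd(a_1,a_2,q)=1$, put
\[
q^*=\frac{q^2}{\gcd(q,D(a))},\qquad\gamma(a,q)=q^{-4}\sum_{s\bmod q}e\Bigl(\frac{a_1H(s)+a_2H'(s)}q\Bigr).
\]
We claim that
\begin{equation}\label{gauss}
|\ker(M(a)\bmod q)|\ll\kappa^2\gcd(q,D(a))^2,\qquad|\gamma(a,q)|\ll\kappa/q^* .
\end{equation}
Let $e_1\mid e_2$ be the elementary divisors of $M(a)$ over $\ZZ[i]$. The order of the kernel is the norm of the ideal $(e_1,q)(e_2,q)$, and $e_2\mid D(a)$. The ideal $(e_1,q)$ is stable under conjugation, so it is generated by $d$ or $(1+i)d$ for some positive integer $d\mid q$. Then $2(a_1H+a_2H')\equiv0\pmod d$, and so $d\mid2\kappa$. This proves the first bound. The second follows from $|\gamma|^2\le q^{-4}|\ker|$. The argument also applies when $k=1$.

\subsection{A homogeneous space}

Let $G=SL_2(\RR[\Xi])\cong SL_2(\RR)^2$ act on $\RR^4\oplus\RR^4$. We measure its elements by the matrix norm on $SL_2(\RR)^2$. Put
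\[
\su(\theta)=\begin{pmatrix}1&0\\ \theta&1\end{pmatrix},\qquad a_X=\begin{pmatrix}X^{-1}&0\\0&X\end{pmatrix},\qquad g_\theta=a_X\su(\theta).
\]
Let $\rho(g)$ be the length of a shortest nonzero vector of $g\ZZ^8$.

Fix a prime $\ell\in[Y,2Y]$, and let $\Gamma$ be the group of matrices in $SL_2(\ZZ[\Xi])$ congruent to $1$ modulo $2\ell^2$. The order $\ZZ[\Xi]$ has conductor at most $2k$. So $\Gamma$ is a congruence subgroup of $SL_2(\KK)$, and its covolume is $O(Y^C)$ by Siegel's volume formula. We give $G/\Gamma$ its invariant probability measure. For functions on it we use the norm
\[
\|F\|=\sup|F|+\sup_{g\ne1,\;x}\frac{|F(gx)-F(x)|}{\|g-1\|}.
\]

We need uniform mixing:
\begin{equation}\label{mix}
\int F_1(gx)F_2(x)\,dx=\int F_1\int F_2+O\bigl(\|g\|^{-c}\|F_1\|\,\|F_2\|\bigr),
\end{equation}
with absolute constants. By the bounds towards the Ramanujan conjecture \cite{BB}, each factor $SL_2(\RR)$ acts on $L^2_0(G/\Gamma)$ with a spectral gap independent of $\KK$ and of the congruence group $\Gamma$. By \cite{CHH} this gives \eqref{mix} with $L^2$-Sobolev norms of a fixed order. Convolution with a bump function of radius $\|g\|^{-c'}$ then gives the stated form.

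\begin{lemma}\label{equi}
Suppose that $\|F\|\le1$ and that $\theta\mapsto F(g_\theta)$ is $\ZZ^2$-periodic. Then
\[
\int_0^1\Bigl|\int_0^1F(g_\theta)\,d\theta_2-\int_{G/\Gamma}F\Bigr|^2d\theta_1\ll Y^CX^{-c}.
\]
\end{lemma}
\pf We first show that every such $F$ satisfies
\begin{equation}\label{horo}
\int_{[0,1]^2}F(g_\theta)\,d\theta=\int_{G/\Gamma}F+O(Y^CX^{-c}).
\end{equation}
Let $\zeta_0\ge0$ be a smooth bump of radius $\varrho$ at the identity of the upper triangular subgroup. Define $\zeta$ on $G$ by
\[
\zeta(p\,\su(\theta))=\zeta_0(p)(1-|\theta_1|)_+(1-|\theta_2|)_+ ,
\]
normalized so that $Z(g\Gamma)=\sum_{\gamma\in\Gamma}\zeta(g\gamma)$ has integral $1$. The support of $\zeta$ has norm $O(k)$, so this sum has $O(k^C)$ nonzero terms. Hence $\|Z\|\ll(Y/\varrho)^C$. Conjugation by $a_X$ does not expand upper triangular matrices, and the integer translates of $(1-|t|)_+$ sum to $1$. Unfolding therefore gives
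\[
\int F(a_Xx)Z(x)\,dx=\int_{[0,1]^2}F(g_\theta)\,d\theta+O(\varrho).
\]
Apply \eqref{mix} and take $\varrho$ to be a small negative power of $X$. This proves \eqref{horo}.

Now assume, as we may, that $\int F=0$. Put $F_V(x)=V^{-1}\int_0^VF(\su(t\Xi)x)\,dt$. Since $\su(t\Xi)g_\theta=g_{\theta+(0,t/X^2)}$, the functions $F$ and $F_V$ have the same integral over $\theta_2$. The quantity to be bounded is thus at most $\int|F_V(g_\theta)|^2d\theta$. By \eqref{mix} we have $\int|F_V|^2\ll V^{-c}$, and $|F_V|^2$ has norm $O((kV)^C)$. So \eqref{horo} gives the bound $V^{-c}+(YV)^CX^{-c}$. Take $V$ to be a small power of $X$. \bsq

Let $S_j$ be the part of $S$ with $H(s)\equiv j\pmod\ell$. In the double sum $S_j\overline{S_{j'}}$, write the two variables as $s+h$ and $s$. Expand the congruence conditions in additive characters of $s$, and apply Poisson summation in $s$. The result is
\begin{equation}\label{poisson}
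S_j(\theta)\overline{S_{j'}(\theta)}=X^4F_{jj'}(g_\theta),\qquad F_{jj'}(g)=\sum_{x\in\ell^{-1}\ZZ^8}\omega_{jj'}(x)\Psi(gx).
\end{equation}
Here $\Psi(y_1,y_2)=\frac14\exp(-\frac\pi2(|y_1|^2+|My_2|^2))$. The coefficient $\omega_{jj'}(h,m)$ vanishes unless $h\in\ZZ^4$. In that case it is $e(-h^TMm/2)$ times a Fourier coefficient of the indicator function of
\[
\{s\bmod\ell:\ H(s+h)\equiv j,\ H(s)\equiv j'\}.
\]
It has modulus at most $1$ and depends only on $(h,m)$ modulo $2\ell\ZZ^8$. So $F_{jj'}$ is a function on $G/\Gamma$. The same computation with $\ell=1$ gives
\begin{equation}\label{weyl}
|S(\theta)|^2\le X^4\sum_{x\in\ZZ^8}\Psi(g_\theta x).
\end{equation}

Finally we define a cutoff. Let $\phi_0$ be $0$ on $[0,1]$, equal to $1$ on $[2,\infty)$, and linear in between. Put
\[
\phi(g)=\phi_0\Bigl(Y^2\min_{r\bmod\ell}\rho\bigl(g\,\su(r/\ell)\bigr)\Bigr).
\]
This is a function on $G/\Gamma$. The function $\phi(g_\theta)$ has period $1/\ell$ in $\theta_1$ and period $1$ in $\theta_2$. Where $\phi\ne0$ we have $\rho\ge Y^{-2}$. Where $\phi\ne1$ we have $\rho\le2\ell Y^{-2}\le4/Y$. On the support of $\phi$, the lattice in \eqref{poisson} has minimum $\gg Y^{-3}$. Differentiating term by term, we obtain $\|F_{jj'}\phi^2\|\ll Y^C$.

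\subsection{Away from the cusps}

\begin{lemma}\label{bulk}
We have
\[
I:=X^{-4}\int_{[0,1]^2}\hat f(\theta_1)\hat f'(\theta_2)S(\theta)\phi(g_\theta)\,d\theta\ll X^{-c}.
\]
\end{lemma}
\pf Let $f_j$ be the restriction of $f$ to the class $j\bmod\ell$. Since $\phi(g_\theta)$ has period $1/\ell$ in $\theta_1$, we may replace $\hat fS$ by $\sum_j\hat f_jS_j$. For each $\theta_1$, consider the $\ell\times\ell$ Gram matrix
\[
\mathsf G_{jj'}(\theta_1)=X^{-4}\int_0^1S_j\overline{S_{j'}}\,\phi(g_\theta)^2\,d\theta_2=\int_0^1(F_{jj'}\phi^2)(g_\theta)\,d\theta_2 .
\]
Apply Cauchy's inequality in $(j,\theta_1)$, and then Bessel's inequality in $\theta_2$. This gives
\begin{equation}\label{bessel}
|I|^2\le X^{-4}\|f\|_2^2\,\|f'\|_2^2\int_0^1\|\mathsf G(\theta_1)\|_{\rm op}\,d\theta_1\le B^2\int_0^1\|\mathsf G(\theta_1)\|_{\rm op}\,d\theta_1 .
\end{equation}
Let $\overline{\mathsf G}$ be the mean of $\mathsf G(\theta_1)$. By Lemma~\ref{equi}, applied to each entry, the last integral is at most $\|\overline{\mathsf G}\|_{\rm op}+O(Y^CX^{-c})$.

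Since $0\le\phi\le1$, removing the cutoff can only increase $\overline{\mathsf G}$ as a positive semidefinite matrix. Without the cutoff the matrix is diagonal. Its $j$th entry is at most
\[
X^{-4}\sum_{H(s)\equiv j\ (\ell)}\Phi(s)\,r(s),\qquad r(s)=\#\{s':H(s')=H(s),\ H'(s')=H'(s)\}.
\]

We claim that $r(s)\ll(B+|s|)^\epsilon$. Let $e_0$ be a standard basis vector, and let $n\ll B^C$ be the index of $\ZZ[\Xi,J]e_0$ in $\ZZ^4$. Write $s=xe_0$ with $x\in\FF$, so that $nx$ is an algebraic integer. For $y\in\KK$ we have $s^TMys=e_0^TMyx\bar xe_0$. The functional $y\mapsto e_0^TMye_0$ on $\KK$ is nonzero, since otherwise $e_0$ would be $M$-orthogonal to $\FF e_0=\QQ^4$. Taking $y=1$ and $y=\Xi$, we see that $H(s)$ and $H'(s)$ determine $x\bar x$. If $s\neq0$, the ideal $(nx)$ divides $(n^2x\bar x)$, whose norm is $O((B+|s|)^C)$. This ideal and $x\bar x$ determine $x$ up to a root of unity. The divisor bound now proves the claim.

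The congruence $H(s)\equiv j$ has $O(\ell^3)$ solutions modulo $\ell$. Hence $\|\overline{\mathsf G}\|_{\rm op}\ll X^\epsilon/\ell$, and
\[
|I|^2\ll B^2\bigl(X^\epsilon Y^{-1}+Y^CX^{-c}\bigr).
\]
The constants $c,C$ here do not depend on $\tau$, so the lemma follows when $\tau$ is small. \bsq

\subsection{In the cusps}

\begin{lemma}\label{cusp}
If $\rho(g_\theta)\le4/Y$, then $\theta=a/q+\beta$, where $\gcd(a_1,a_2,q)=1$ and
\[
q^*w(\beta)\ll B^CX^2Y^{-2},\qquad|S(\theta)|\ll\frac{B^CX^4}{q^*w(\beta)} .
\]
\end{lemma}
\pf Write $\rho=\rho(g_\theta)$. The group $G$ preserves the symplectic form $h^TMm'-m^TMh'$, which is integral on $\ZZ^8$. So the vectors of $g_\theta\ZZ^8$ shorter than $cB^{-1/2}$ span an isotropic subspace, of dimension at most $4$. Every ball of diameter $cB^{-1/2}$ therefore contains $O(\rho^{-4})$ lattice points. By \eqref{weyl}, $|S(\theta)|\ll B^CX^2\rho^{-2}$. It now suffices to find $a,q$ with $q^*w(\beta)\ll B^C\rho^2X^2$.

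A shortest vector gives $h,m\in\ZZ^4$ with $|h|\le\rho X$ and $|\theta h+m|\le\rho/X$, and necessarily $h\ne0$. For $x\in\{1,\Xi\}$ we have $(Jxh)^TM\theta h=0$. So the integer $(Jxh)^TMm$ is $O(B^C\rho^2)$, and it vanishes. The $M$-orthogonal complement of $J\KK h$ is $\KK h$. Hence $m=-\theta_0h$ with $\theta_0=a/q\in\KK$.

Put $\beta=\theta-\theta_0$, and let $h_\pm\ne0$ be the components of $h$ in the eigenplanes of $\Xi$. Then $|h_\pm|\ll B^C\rho X$ and $|\beta^\pm||h_\pm|\ll B^C\rho/X$. Consequently
\[
w(\beta)\ll\frac{B^C\rho^2X^2}{|h_+||h_-|}.
\]
The lattice $\{x\in\ZZ^4:\theta_0x\in\ZZ^4\}$ has index $\gg(q^*/\kappa)^2$, by \eqref{gauss}. It contains $\ZZ[\Xi,J]h$, which has index $\ll B^C|h_+|^2|h_-|^2$. Thus $q^*\ll B^C|h_+||h_-|$, as required. \bsq

Near fractions with small denominator we need a bound without the factor $B^C$. Let $\mathfrak M$ be the set of $\theta=a/q+\beta$ with $q\le Y$ and $|\beta|\le Y/N$.

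\begin{lemma}\label{major}
On $\mathfrak M$ we have $|S(\theta)|\ll\sigma\kappa X^4/(q^*w(\beta))+X^3Y^2$.
\end{lemma}
\pf Split $s$ into classes modulo $q$ and compare each sum with an integral. This gives $S(\theta)=\gamma(a,q)\mathcal J+O(X^3Y^2)$, where $\mathcal J=\int\Phi(y)e(\frac12y^TM(\beta)y)\,dy$. The matrix $M(\beta)$ has two double eigenvalues $t_1,t_2$, and
\[
X^8|\mathcal J|^{-2}=(1+X^4t_1^2)(1+X^4t_2^2),\qquad|t_1t_2|=\lambda|\beta^+\beta^-| .
\]
Pairing $\beta_1H+\beta_2H'$ with $H$ and $H'$ gives $\beta_1-k\beta_2$ and $\beta_2-k\beta_1$. Hence $\max|t_i|\gg k|\beta|/B$. It follows that $X^8|\mathcal J|^{-2}\gg\sigma^{-2}w(\beta)^2$. Now use \eqref{gauss}. \bsq

For $Q,U\ge1$ put
\[
\Sigma(Q,U)=\sum_{Q\le q<2Q}\ \sum_{\substack{a\bmod q\\ \gcd(a_1,a_2,q)=1}}\frac1{q^*}\int_{U\le1+N|\beta|<2U}\bigl|\hat f(\tfrac{a_1}q+\beta_1)\hat f'(\tfrac{a_2}q+\beta_2)\bigr|\,\frac{d\beta}{w(\beta)} .
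\]

\begin{lemma}\label{arcs}
If $QU\le NY^{-7/4}$, then
\[
\Sigma(Q,U)\ll\min\bigl(\eps Q^2U^2,\ (QU)^{-1/12}+Y^{-1/2}\bigr).
\]
\end{lemma}
\pf The first bound follows from $|\hat f|\le\eps N$, $q^*\ge q$ and Cauchy's inequality for $\hat f'$.

For the second, put $\mathcal N(x)=\int_{|t|\le2U/N}|\hat f(x+t)|^2dt$, and define $\mathcal N'$ from $f'$ in the same way. The $L^2$ norm of $1/w$ on the region of integration is $O(N^{-1}U^{-1/2})$. So the integral is
\[
\ll N^{-1}U^{-1/2}\,\mathcal N(a_1/q)^{1/2}\,\mathcal N'(a_2/q)^{1/2}.
\]

Fix $q$ and $a_1$, and let $r$ be the reduced denominator of $a_1/q$. If $d$ divides both $q$ and $D(a)$, then $a_1$ is prime to $d$, so $d\mid r$. The congruence $(x-k)^2\equiv k^2-1\pmod d$ has $O(d^\epsilon\gcd(d,k^2-1)^{1/2})$ solutions. Therefore
\[
\sum_{a_2}\frac1{q^*}\ll q^{-1}r^\epsilon\min(r^{1/2},k).
\]
The sum of $1/q$ over multiples of $r$ in $[Q,2Q)$ is $O(1/r)$. The intervals of radius $2U/N$ around the fractions with $V\le r<2V$ overlap with multiplicity $O(1+V^2U/N)$. By Parseval's identity, these fractions contribute
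\[
\ll V^{-1+\epsilon}\min(V^{1/2},k)(1+V^2U/N)N\ll N\bigl(V^{-1/3}+kV^{1+\epsilon}U/N\bigr)
\]
to $\sum_{q,a}\mathcal N(a_1/q)/q^*$. The whole sum is thus $O(N)$, and its part with $r\ge\sqrt Q$ is $O(N(Q^{-1/6}+Y^{-1}))$. The same holds for $\mathcal N'$.

The two reduced denominators have least common multiple $q$, so one of them is at least $\sqrt Q$. Apply Cauchy's inequality in each of the two cases. \bsq

\paragraph{Proof of Theorem~\ref{bil}.}
By Lemma~\ref{bulk}, it remains to bound the integral of the absolute value in \eqref{circle} over the set $\rho(g_\theta)\le4/Y$. Let $Q,U$ run over powers of $2$. By Lemmas~\ref{major} and~\ref{arcs}, the part in $\mathfrak M$ contributes
\[
\ll\sigma\kappa\sum_{Q,U\le2Y}\Sigma(Q,U)+Y^6/X\ll\sigma\kappa\bigl(\eps^c+Y^{-1/2}\log^2X\bigr)+Y^6/X .
\]
Outside $\mathfrak M$, the representation in Lemma~\ref{cusp} has $Y\ll QU\le NY^{-7/4}$. By Lemma~\ref{arcs}, that part contributes $O(B^CY^{-1/12}\log^2X)$. \bsq

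\section{The Prime Number Theorem}

Put $\vartheta(n)=\log|n|$ if $|n|$ is prime, and $\vartheta(n)=0$ otherwise. Let $c_q$ be the Ramanujan sum. For a finite set $\sQ$ of odd integers put
\[
L_\sQ(n)=\sum_{q\in\sQ}\frac{\mu(q)}{\varphi(q)}\,c_q(n).
\]
Let $L_Q$ correspond to the set of all odd $q\le Q$. Following Heath-Brown \cite{HB}, we approximate $\vartheta$ by $\Lambda_Q=2\cdot1_{\rm odd}L_Q$. This is the sum of $\mu(q)c_q/\varphi(q)$ over those $q$ whose odd part is at most $Q$.

Throughout, $Q$ is a fixed power of $\log X$, and implied constants may depend on that power. For $j\in\{0,1,2\}$ put $E_j(n)=(\vartheta-\Lambda_Q)(n/2^j)$, with the value $0$ if $2^j\nmid n$.

\begin{lemma}\label{model}
Let $H,H'$ be as in Theorem~\ref{bil}, and put $N_1=N\log^2X$. Suppose that $\sum_{|n|\le N_1}|f'(n)|^2\ll N_1\log X$ and $f'(n)\ll\log^{O(1)}(X+|n|)$. Then
\[
\EE\,E_j(H)f'(H')\ll\sigma\kappa\,Q^{-c}\log^CX+X^{-c}.
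\]
The hypotheses hold for $f'=E_j$, and for bounded multiples of $L_\sQ$ with $\sQ\subset[1,Q]$.
\end{lemma}
\pf The last assertion follows from the orthogonality of Ramanujan sums. The Gaussian weight allows us to truncate both functions to $|n|\le N_1$. After dividing them by $\log^2X$, we can apply Theorem~\ref{bil}, provided that
\[
\sum_{1\le n\le V}(\vartheta-\Lambda_Q)(n)e(n\theta)\ll VQ^{-1/2}\log^4X\qquad(V\asymp N_1).
\]
This bound is classical. Suppose that $|\theta-a/q|\le Q^2/V$ for a reduced fraction in which $q$ has odd part at most $Q$. By the Siegel--Walfisz theorem, the sums for $\vartheta$ and $\Lambda_Q$ then have the same main term, up to $O(V/Q)$. Otherwise the sum for $\Lambda_Q$ is $O(V/Q)$. Dirichlet's theorem then gives an approximation with $Q<q\le V/Q^2$, and Vinogradov's estimate \cite[Ch.~13]{IK} bounds the sum for $\vartheta$. \bsq

If $F$ has period at most $X^{1/10}$, then Poisson summation shows that
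\begin{equation}\label{periodic}
\EE F=(\text{mean of }F\text{ over a period})+O(e^{-X}\sup|F|).
\end{equation}
Let $H\ne H'$ lie in $\sH$, and let $p$ be prime. Each form is nondegenerate modulo $p$, so $p\mid H(s)$ has density $1/p+O(p^{-2})$. If $p\nmid2\kappa$, the proof of \eqref{gauss} gives $\sum_{a\ne0}|\gamma(a,p)|\ll1$. In that case $p$ divides both values with density $O(p^{-2})$. If $p\mid\kappa$, the two divisibility conditions coincide.

\begin{lemma}\label{tail}
Let $H\ne H'$ lie in $\sH$, and let $\sQ\subset(z,Q]$. Let $\alpha$ be a function of period $8$ with $|\alpha|\le2$. Then
\[
\EE\,(\alpha L_\sQ)(H)\,(\alpha L_\sQ)(H')\ll z^{-1/2}\kappa^\epsilon+X^{-1}.
\]
\end{lemma}
\pf By \eqref{periodic} and the Chinese remainder theorem, the term indexed by $(q,q')$ is bounded by a constant times a product over $p\mid qq'$. If $p$ divides only one of $q,q'$, its factor is $O(p^{-2})$. If $p$ divides both, its factor is $O(p^{-2})$ when $p\nmid\kappa$, and $O(p^{-1})$ when $p\mid\kappa$. Multiply each term by $(\operatorname{lcm}(q,q')/z)^{1/2}\ge1$ and extend the sum to all $q,q'$. The result is
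\[
\ll z^{-1/2}\prod_p\bigl(1+O(p^{-3/2})\bigr)\prod_{p\mid\kappa}\bigl(1+O(p^{-1/2})\bigr),
\]
which proves the lemma. \bsq

For fixed $z\ge2$ let $W=\prod_{p\le z}p$ and $\nu_z(n)=\frac W{\varphi(W)}1_{\gcd(n,W)=1}$.

\begin{lemma}\label{var}
Fix $s_*$. Let $X\to\infty$ with $B\le X^{\eta_1/2}$ and $B^\delta/\log X\to\infty$. Then
\[
\lim_{z\to\infty}\ \limsup_{X\to\infty}\ \EE\,\Bigl|\frac1{|\sH(B)|}\sum_{H\in\sH(B)}(\vartheta-\nu_z)(H)\Bigr|^2=0 .
\]
\end{lemma}
\pf Expand the square, and put $t(H,H')=\EE\,(\vartheta-\nu_z)(H)(\vartheta-\nu_z)(H')$.

Apply Selberg's upper bound sieve with the primes up to $X^{1/100}$, using \eqref{periodic} and the densities above. Prime values below $X^{1/100}$ are negligible, since a box of side $V\geq1$ contains $O(V^3)$ solutions of $H(s)=n$. We obtain
\[
\EE\,\vartheta(H)^2\ll\log X,\qquad\EE\,\vartheta(H)\vartheta(H')\ll\kappa/\varphi(\kappa)\quad(H\ne H').
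\]
The same densities give $\EE\,\nu_z(H)\nu_z(H')\ll\kappa/\varphi(\kappa)$, with a constant independent of $z$ once $X$ is large.

The diagonal therefore contributes $O(B^{-\delta}\log X)=o(1)$. Since $\vartheta$ and $\nu_z$ are nonnegative, each other pair has $t(H,H')\le C\kappa/\varphi(\kappa)$. Now $(\kappa/\varphi(\kappa))^2\ll1+\log\kappa$. By Cauchy's inequality and Theorem~\ref{stats}(3),(4), the pairs that are not $K$-good contribute at most a quantity that tends to $0$ as $K\to\infty$, uniformly in $z$.

For a $K$-good pair we have $\sigma\kappa\ll K^2$, and $k\ge2$ once $B$ is large. Write
\[
\vartheta-\nu_z=E_0+2\cdot1_{\rm odd}L_\sQ,\qquad\sQ=\{q\le Q:\ q\text{ odd and squarefree},\ q\nmid W\}.
\]
If $Q$ is a large enough power of $\log X$, Lemma~\ref{model} shows that every term involving $E_0$ is $o(1)$. By Lemma~\ref{tail}, the remaining term is $O(Kz^{-1/2})$. Let $z\to\infty$, and then $K\to\infty$. \bsq

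\paragraph{Proof of Theorem~\ref{pnt}.}
Take $X=\sqrt R$ and $\eta_0=\eta_1/5$, and fix a small $\eta>0$. By Theorem~\ref{stats}(1), each $s_*\in\Omega_\eta$ has a neighborhood on which
\[
|H(s)-H(s_*)|\le\eta|H(s_*)|\qquad\text{for all }H\in\sH .
\]
Finitely many of these neighborhoods cover $\Omega_\eta$. By Lemma~\ref{family}, after discarding $O(\eta R^2)$ packings we may assume that $s_\sP/X$ lies in $\Omega_\eta$ and in one of them.

The set of forms with $H(s_\sP)\le T$ then lies between $\sH(B_-)$ and $\sH(B_+)$, where $B_\pm=T/((1\mp\eta)R)$. The cardinalities of these two sets have ratio $1+O(\eta)$ for large $R$.

By Theorem~\ref{stats}(2), if $z$ and then $R$ are large, the mean of $\nu_z(H(s_\sP))$ over $\sH(B_\pm)$ is within $\eta$ of $L(2,\chi_4)$. Since $\Phi(s_\sP)\gg_\eta1$, Lemma~\ref{var} and Chebyshev's inequality allow us to choose $z$ so that the mean of $(\vartheta-\nu_z)(H(s_\sP))$ is at most $\eta$ in absolute value, apart from $\eta R^2$ further packings in all. The bounding circle contributes at most $\log R=o(B_-^\delta)$. As $\vartheta\ge0$, we conclude that
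\[
\psi_\sP(T)=\bigl(L(2,\chi_4)+O(\eta)\bigr)N_\sP(T)
\]
for all but $O(\eta R^2)$ packings. Since $\eta$ is arbitrary, the theorem follows. \bsq

\paragraph{Proof of Theorem~\ref{mob}.}
Davenport's estimate \cite[Ch.~13]{IK} states that $\sum_{n\le V}\mu(n)e(n\theta)\ll_AV(\log V)^{-A}$ for every $A$. With the truncation used in Lemma~\ref{model}, Theorem~\ref{bil} gives $\EE\,\mu(|H|)\mu(|H'|)=o(1)$ for $K$-good pairs. Every other term, including the diagonal ones, is $O(1)$. So the mean of $\mu(|H|)$ over $\sH(B)$ tends to $0$ in mean square whenever $B\to\infty$ with $B\le X^{\eta_1/2}$. Now argue as above, bounding the circles of $\sH(B_+)\setminus\sH(B_-)$ trivially. \bsq

\section{Prime Triples}

The circles tangent to both $H_1$ and $H_2$ form the chain
\[
C_t(s)=|ts_1+s_2|^2-H_1(s)\qquad(t\in\ZZ).
\]
Indeed $C_0=H_3$, $C_1=H_4$ and $C_{t+1}=2(H_1+H_2+C_t)-C_{t-1}$. Each $(H_1,H_2,C_t,C_{t+1})$ is thus a Descartes configuration of the packing. The pair $C_t,C_{t'}$ has $k=2(t-t')^2-1$.

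\begin{theorem}\label{chain}
Let $A>0$ and $j\in\{0,1,2\}$. All but $O_A(X^4(\log X)^{-A})$ primitive $s$ with $|s|\le X$ have the following property. If some value $C_t(s)$ is exactly divisible by $2^j$, then $C_t(s)=2^jp$ for an odd prime $p$ and some $1\le t\le(\log X)^{O_A(1)}$.
\end{theorem}
\pf Let $K$ be the integer part of a large power of $\log X$, and put $z=K^{1/4}$. Let $Q$ be a much larger power of $\log X$. Let $\alpha(n)=2$ if $2^j$ exactly divides $n$, and $\alpha(n)=0$ otherwise. Let $\vartheta_j(n)=\vartheta(n/2^j)$, with the value $0$ if $2^j\nmid n$. Then
\[
\vartheta_j-\alpha L_z=E_j+\alpha L_\sQ,\qquad\sQ=\{q\text{ odd}:z<q\le Q\}.
\]

For $t,t'\le K$ with $|t-t'|\ge2$ we have $\sigma\kappa\ll K^8$, so Lemmas~\ref{model} and~\ref{tail} apply. For the other $O(K)$ pairs we use $|L_z|\le z$. This gives
\begin{equation}\label{chainvar}
\EE\,\Bigl|\frac1K\sum_{t\le K}(\vartheta_j-\alpha L_z)(C_t)\Bigr|^2\ll K^{-1/10}.
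\end{equation}

For odd $p$, the polynomial $t\mapsto C_t(s)$ vanishes identically modulo $p$ only if $p$ divides $H_1(s),\dots,H_4(s)$. This event has density $O(p^{-2})$ and does not occur for primitive $s$. Put $\chi_s(p)=0$ in that event. Otherwise let $\chi_s(p)+1\in\{0,1,2\}$ be the number of roots modulo $p$. Extend $\chi_s$ multiplicatively. For primitive $s$, summing over complete periods in $t$ gives
\[
\frac1K\sum_{t\le K}(\alpha L_z)(C_t(s))=\bar\alpha(s)\,\mathfrak S(s)+O(z^2/K),\qquad\mathfrak S(s)=\sum_{\substack{q\le z\\ q\text{ odd}}}\frac{\mu(q)\chi_s(q)}{\varphi(q)} .
\]
Here $\bar\alpha(s)$ is the mean of $\alpha(C_t(s))$ over $t\bmod8$. It is at least $1/4$ under the hypothesis on $s$.

We compare $\mathfrak S(s)$ with
\[
\prod_{2<p\le z}\Bigl(1-\frac{\chi_s(p)}{p-1}\Bigr)\gg\frac1{\log z}.
\]
The difference is a sum over odd squarefree $q>z$ with no prime factor above $z$. By Rankin's trick, the terms with $q>X^{1/20}$ contribute $O(X^{-1/(20\log z)}\log^Cz)$, which is negligible. The mean of $\chi_s(p)$ over $s\bmod p$ is $O(1/p)$, because each $C_t(s)$ is divisible by $p$ with density $1/p+O(p^{-2})$. So, exactly as in Lemma~\ref{tail}, the sum of the other terms has mean square $O(z^{-1/2})$.

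Combine this with \eqref{chainvar} and Chebyshev's inequality. Outside a set of $O(X^4K^{-1/10}\log^2X)$ spinors, the hypothesis implies
\[
\sum_{t\le K}\vartheta_j(C_t(s))\gg K/\log X .
\]
Each term is $O(\log X)$. At most one value $C_t(s)$ is negative. Unless $s_1=0$, which we may discard, at most two values equal $2^{j+1}$. Taking $K$ to be a large enough power of $\log X$ completes the proof. \bsq

\paragraph{Proof of Theorem~\ref{triple}.}
We apply Theorem~\ref{chain} three times, to ordered primitive Descartes quadruples. A quadruple determines its packing, so discarding some number of quadruples discards at most that many packings. By Lemma~\ref{family}, we may assume that the root quadruple has entries $O(R(\log R)^A)$. Each application increases the entries by a power of $\log R$. At each stage we choose the exponent in Theorem~\ref{chain} so large that only $O(R^2(\log R)^{-A})$ quadruples of the current size are exceptional.

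Order the root quadruple as $(o,o',e,e')$, with $o,o'$ odd and $e,e'$ even. Its chain takes the values $e$, $e'$ and $2(o+o'+e')-e$. If $8$ divides both $e$ and $e'$, the Descartes equation modulo $8$ gives $o+o'\equiv2\pmod4$, and the third value is $4$ modulo $8$. In all cases some value is exactly divisible by $2$ or by $4$. The first application gives a configuration $(o,o',2^jr,e'')$, with $r$ an odd prime and $j\in\{1,2\}$.

Reorder it as $(2^jr,e'',o,o')$. The chain takes the odd value $o$, so the second application gives a configuration $(2^jr,e'',p,o'')$, with $p$ an odd prime and $o''$ odd.

Reorder this as $(2^jr,p,o'',e'')$. The chain takes the odd value $o''$, so the third application gives a circle of odd prime curvature $q$ tangent to the first two. \bsq

\section{Concluding remarks}

The exponent $\eta_0$ is small, and we have not tried to optimize it. It is limited by the rate of mixing in \eqref{mix}. For a fixed packing the spinor $s$ no longer varies, and the conjecture \eqref{FS} remains open.

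Fuchs and Sanden also conjectured an asymptotic formula for tangent pairs of prime circles. Its variance involves four Hermitian forms at once. So does the problem of making the fourth curvature in Theorem~\ref{triple} prime up to a power of $2$. The argument of \S4 works because the bound from square-root cancellation for two forms is exactly borderline, and it does not reach four.

\end{document}
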